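\documentclass{amsart}
\usepackage{amssymb}
\usepackage{booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Her}{Her}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PGU}{PGU}
\DeclareMathOperator{\PGO}{PGO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\Aut}{\mathbf{Aut}}
\newcommand{\Isom}{\mathbf{Isom}}
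\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\kb}{\bar{k}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ay}{\mathsf{A}}
\newcommand{\dee}{\mathsf{D}}
\newcommand{\ee}{\mathsf{E}}
\newcommand{\eff}{\mathsf{F}}
\newcommand{\gee}{\mathsf{G}}

\begin{document}

\title{Albert algebras with the same invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre asked whether an Albert algebra over a field is determined by its cohomological invariants $f_3$, $f_5$ and $g_3$. We prove that it is over every field of characteristic $3$, and over every purely transcendental extension of $\CC$, of $\RR$, or of a number field. Over an arbitrary field, we prove that two Albert algebras with the same $f_3$ and $f_5$ are isomorphic if they become so over a tower of quadratic extensions. This reduces Serre's question to first Tits constructions.
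\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An Albert algebra over a field $k$, or equivalently a $k$-group of type $\eff_4$, has three cohomological invariants
\[
f_3 \in H^3(k,\ZZ/2), \qquad f_5 \in H^5(k,\ZZ/2), \qquad g_3 \in H^3(k,\ZZ/3),
\]
suitably interpreted in characteristics $2$ and $3$. Serre \cite{Se95} asked whether they determine the algebra. We answer this question for two large classes of fields, and reduce it to first Tits constructions for all fields.

\subsection*{Why this question?}
The classification of Albert algebras over $\ZZ$ in \cite{GPR23} starts from their classification over $\QQ$ and $\RR$. Over those fields $g_3$ vanishes, all Albert algebras are reduced, and quadratic forms tell them apart. Serre's question asks for the corresponding theorem over fields that carry Albert division algebras. It is widely regarded as the main problem about Albert algebras, see \cite[\S6]{GH06} and \cite[\S14]{Pe19}, and it is recorded as open in the recent paper \cite{PT26}.

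In characteristic different from $2$ and $3$, Rost \cite{Ro02} showed that algebras with the same invariants become isomorphic over two extensions of coprime degrees. Parimala, Sridharan and Thakur \cite{PST98, Th99} treated pairs of Albert algebras built from the same associative algebra.

\subsection*{Our contribution}
We prove three theorems.
\begin{itemize}
\item Over any field, Albert algebras with the same $f_3$ and $f_5$ that become isomorphic over a tower of quadratic extensions are isomorphic (Theorem \ref{descent}). Hence the three invariants classify all Albert $k$-algebras as soon as $g_3$ classifies the first Tits constructions over $k$ (Corollary \ref{reduction}).
\item If the invariants classify over a field $k$ of characteristic $0$, then they classify over $k(t)$ (Theorem \ref{ascent}). In particular, they classify over $\QQ(t_1,\dots,t_n)$, $\RR(t_1,\dots,t_n)$ and $\CC(t_1,\dots,t_n)$ for all $n$.
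\item The invariants classify over every field of characteristic $3$ (Theorem \ref{char3}).
\end{itemize}
Over the fields in the last two items, it follows that $f_3$ and $g_3$ classify Albert algebras up to isotopy, and that an $\eff_4$-torsor with a zero-cycle of degree $1$ is trivial (Corollary \ref{final}).

We do not settle Serre's question over all fields. The preprint \cite[Th.~3.7]{CLP22} states that $g_3$ classifies first Tits constructions over every field. We know of no published version, have not checked its proof, and do not use it. By Corollary \ref{reduction}, that statement would give a positive answer for all Albert algebras over all fields.

\subsection*{The method}
To show that $J \cong J'$, we try to embed a $9$-dimensional subalgebra of $J'$ in $J$. This problem is encoded by a group of type $\ee_6$, a twisted form of an entry in the magic square: the embedding exists, up to isotopy, when its Lie algebra has a rational element in the minimal nilpotent orbit. Such elements produce rational subalgebras of type $\ay_2$ (\S\ref{root.sec}), and these drive the descent theorem. Over $k(t)$ we enlarge the group to one of type $\ee_8$ that has good reduction along the whole affine line, even where $J$ does not, and is therefore constant. The affine line is also the main tool in \cite{Ro02}, and the Rost invariant of $\ee_8$ modulo $3$ is studied in \cite{Ch10}. In characteristic $3$, a computation with differential forms reduces the problem to a consequence of the theorem on $k(t)$.

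\section{Notation}

We write $\kb$ for an algebraic closure of the field $k$, and indicate extension of scalars by a subscript. A \emph{quadratic tower} is an extension obtained by finitely many successive quadratic extensions. We say that \emph{the invariants classify over $k$} if Albert $k$-algebras with the same $f_3$, $f_5$ and $g_3$ are isomorphic.

For an Albert algebra $J$ we follow \cite{GPR23}. Thus $N$, $\Tr$ and $\sharp$ are the norm, trace and adjoint, $\times$ is the bilinearization of $\sharp$, and $J^{(u)}$ is an isotope. The group $\Isom(J)$ of isometries of $N$ is simply connected of type $\ee_6$, and $\phi^\dagger$ is the inverse transpose of $\phi$ for the trace form. An element $x \neq 0$ has \emph{rank one} if $x^\sharp = 0$. A \emph{frame} is a triple of orthogonal primitive idempotents.

In \S\S\ref{iso.sec}--\ref{rational.sec} all fields have characteristic $0$, except in the statements that say ``any characteristic''.

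\section{Background on Albert algebras}

The following facts hold in every characteristic. See \cite[\S\S19, 39, 40]{KMRT}, \cite{GPR24}, \cite{Pe04}, \cite{PR84} and \cite{PR97}; most of them are collected in \cite[\S\S2--3]{PT26}.

\begin{enumerate}
\renewcommand{\theenumi}{A\arabic{enumi}}
\item \label{A.red} An Albert algebra is reduced if $g_3 = 0$ and is a division algebra otherwise. Reduced algebras are classified by $f_3$ and $f_5$. Isotopic algebras have the same $f_3$ and $g_3$.

\item \label{A.first} One has $f_3(J) = 0$ if and only if $J$ is a first Tits construction $J(D,\lambda)$, with $D$ central simple of degree $3$. In that case $J$ is isomorphic to all of its isotopes, and $g_3(J) = [D] \cup (\lambda)$. The algebra $J(D,\lambda)$ depends only on $\lambda$ modulo $\Nrd(D^\times)$. It is split if $\lambda \in \Nrd(D^\times)$ and division otherwise. Every Albert algebra containing $D^+$ is of the form $J(D,\lambda)$.

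\item \label{A.nine} Let $B$ be central simple of degree $3$ over a quadratic \'etale $k$-algebra $K$, with a unitary involution $\tau$. Write $\Sym(B,\tau)$ for the Jordan algebra of symmetric elements. Its isotopes are the algebras $\Sym(B,\tau')$. The unitary involutions on $B$ are classified by a $3$-fold Pfister form $f_3(\tau)$, and there is one with $f_3(\tau) = 0$, called \emph{distinguished}. If $B$ is split, this is the involution adjoint to an isotropic hermitian form.

\item \label{A.second} An Albert algebra $J$ containing $\Sym(B,\tau)$ is a second Tits construction $J(B,\tau,u,\mu)$, and one may take $\Nrd(u) = N_{K/k}(\mu) = 1$, as we always do. Then $J_K \cong J(B,\mu)$. The invariant $f_3(J)$ does not depend on $\mu$, and equals $f_3(\tau)$ if $u = 1$. If $\tau$ is distinguished, then $f_5(J) = 0$. The pointwise stabilizer of $\Sym(B,\tau)$ in $\Aut(J)$ is a special unitary group of $B$, and $J$ is the twist of the reduced algebra $J(B,\tau,u,1)$ by the class that $\mu$ defines in $H^1$ of the center of this stabilizer.

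\item \label{A.sub} An Albert division algebra contains separable cubic subfields. Such a subfield and any element outside it generate a subalgebra of the form $\Sym(B,\tau)$.
\end{enumerate}

\begin{lem} \label{common}
Let $D$ be a central simple $k$-algebra of degree $3$.
\begin{enumerate}
\item \label{common.1} Albert algebras that contain $D^+$ and have the same $g_3$ are isomorphic.
\item \label{common.2} If $D$ is the cyclic algebra $(\chi,b)$, then $J(D,c)$ contains $(\chi,c)^+$.
\end{enumerate}
\end{lem}

\begin{proof}
In \eqref{common.1} the algebras are $J(D,\lambda)$ and $J(D,\lambda')$, and $g_3(J(D,\lambda/\lambda')) = 0$. So $\lambda/\lambda'$ is a reduced norm. For \eqref{common.2}, let $L \subset D$ be the cyclic extension given by $\chi$. The subalgebra $L \oplus L \oplus L$ of $J(D,c)$ is isomorphic to $(\chi,c)^+$, as one sees by comparing norms.
\end{proof}

The next lemma is well known for separable extensions. We include the proof, a degree argument in the style of Springer, because we also need the inseparable case.

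\begin{lem} \label{springer}
Let $J$ be an Albert division algebra and $L/k$ a cubic field extension such that $J_L$ is reduced. Then $L$ embeds in an isotope of $J$.
\end{lem}

\begin{proof}
Write $L = k[t]/(f)$ with $f$ monic. Lift a rank one element of $J_L$ to $y \in J[t]$ of degree at most $2$. Then $y^\sharp = fz$ with $z = z_1 t + z_0$. From $N(y)y = y^{\sharp\sharp} = f^2 z^\sharp$ we get $N(y) = cf^2$ with $c \in k$, and $c \ne 0$ because $N$ is anisotropic. Now $N(y^\sharp) = N(y)^2$ gives $N(z) = c^2 f$. In the isotope with identity element $z_1$, the element $-z_0$ has generic minimal polynomial $f$.
\end{proof}

\section{Background on torsors}

Let $\bG$ be a connected reductive group. We use the following results, the last two only in characteristic $0$.

\begin{enumerate}
\renewcommand{\theenumi}{T\arabic{enumi}}
\item \label{T.dvr} If $\bG$ is defined over a complete discrete valuation ring $R$ with fraction field $F$ and residue field $k$, then $H^1(R,\bG) \to H^1(k,\bG)$ is bijective and $H^1(R,\bG) \to H^1(F,\bG)$ is injective; see \cite{Gu22}.

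\item \label{T.line} If $\bG$ is defined over $k$, and a class in $H^1(k(t),\bG)$ extends over the completed local ring of each closed point of $\mathbb{A}^1_k$, then the class comes from $H^1(k,\bG)$. Indeed, it extends to $\mathbb{A}^1_k$ by \cite[Lemma 4.1.3]{Ha67}, and is then constant by \cite{RR84}.

\item \label{T.norm} Let $\bG$ be semisimple with center $\bZ$, and let $\delta \colon \bG_{\mathrm{ad}}(F) \to H^1(F,\bZ)$ be the connecting map. Write $R\bG_{\mathrm{ad}}(F)$ for the group of values $g(1)$, where $g \in \bG_{\mathrm{ad}}(F(t))$ is defined at $0$ and $1$ and $g(0) = 1$. For $F/k$ finite, corestriction maps $\delta(R\bG_{\mathrm{ad}}(F))$ into $\delta(R\bG_{\mathrm{ad}}(k))$. This is Gille's norm principle \cite[Th.~II.3.2]{Gi97}.
\end{enumerate}

The following is a special case of a theorem of Bhaskhar \cite{Bh16}.

\begin{lem} \label{coprime}
Let $k$ have characteristic $0$, and let $\bH$ be a semisimple $k$-group all of whose simple factors over $\kb$ have type $\ay_2$. Two classes in $H^1(k,\bH)$ that agree over two extensions of coprime degrees are equal.
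\end{lem}

\begin{proof}
After twisting, one of the classes is trivial. The group $\bH_{\mathrm{ad}}$ is a product of Weil restrictions of groups $\PGU(B,\tau)$, whose torsors are classified by a Brauer class and a Pfister form \eqref{A.nine}. So the other class dies in $H^1(k,\bH_{\mathrm{ad}})$, and it comes from a class $z$ with values in the center. Over both extensions, $z$ is in the image of $\delta$. Groups of rank $2$ are rational, hence so is $\bH_{\mathrm{ad}}$. By \eqref{T.norm}, $z$ is in the image of $\delta$ over $k$.
\end{proof}

\section{Cubic subfields and isotopy} \label{iso.sec}

Let $J$ be an Albert $k$-algebra and $L \subset J$ a cubic \'etale subalgebra. The pointwise stabilizer $\bM := \Aut(J/L)$ is simply connected of type $\dee_4$. Its center $\bZ$ consists of the operators $U_w$ with $w \in L_{\kb}$, $w^2 = 1$ and $N(w) = 1$. Thus $H^1(F,\bZ)$ is the group of square classes of $L_F^\times$ of square norm, and twisting $J$ by the class of $m$ gives the isotope $J^{(m)}$. Put
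\[
\cK_J(F) := \ker\big(H^1(F,\bZ) \to H^1(F,\Aut(J))\big).
\]
The Skolem--Noether theorem of Garibaldi and Petersson \cite{GP16} says that any embedding $i \colon L \to J$, composed with multiplication by a suitable element of $L^\times$, extends to an element of the structure group of $J$. Equivalently:
\begin{equation} \label{SN}
\text{the pair $(J,i)$ is the twist of the pair $(J,L)$ by a class in $\cK_J(k)$.}
\end{equation}

For the rest of this section, $L$ is a field. If $\kappa/k$ is an extension such that $L_\kappa$ is a field, then an element of $L_\kappa((\pi))$ of square norm has even valuation, so
\begin{equation} \label{inert}
H^1(\kappa((\pi)),\bZ) = H^1(\kappa,\bZ).
\end{equation}

For symmetric $3$-by-$3$ matrices in place of $J$, the next lemma concerns one of the Fano threefolds studied in \cite{KP24}.

\begin{lem} \label{frames}
The variety $\Aut(J)/\bM$ of embeddings $L \to J$ is $k$-rational.
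\end{lem}

\begin{proof}
Over $\kb$, an embedding is a frame $(e_1,e_2,e_3)$. Let $(\eps_1,\eps_2,\eps_3)$ be the frame of $L$. Let $Q_i$ be the $8$-dimensional projective quadric of rank one elements in the Peirce space $J_0(\eps_i) = \eps_i \times J$. The product $Q_1 \times Q_2 \times Q_3$ descends to the Weil restriction of an isotropic quadric over $L$, which is rational of dimension $24$. Put $r_i := \eps_i \times e_i$. Since $\Aut(J)/\bM$ also has dimension $24$, it suffices to show that the rational map $(e_i) \mapsto ([r_i])$, which is defined over $k$, is generically injective.

Take indices modulo $3$ and put $s_i := r_{i+1} \times r_{i+2}$. We restrict to the open set where $\Tr(r_i)$, $\Tr(s_i)$ and $N(r_1+r_2+r_3)$ are nonzero; it contains the frame $e_i = \eps_{i+1}$. There $r_i$ is a multiple of a primitive idempotent orthogonal to $\eps_i$ and $e_i$, so $\eps_i$ and $e_i$ are distinct elements of $r_i \times J$.

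The $r_i$ form a frame of an isotope, so $r_i = \phi(\eps_i)$ for some $\phi$ in the structure group. Applying $\phi^\dagger$ to the Peirce decomposition gives
\[
J_{\kb} = \bigoplus\nolimits_i (\kb s_i \oplus V_i), \qquad r_i \times J_{\kb} = \kb s_{i+1} \oplus \kb s_{i+2} \oplus V_i,
\]
and a rank one element $x s_{i+1} + y s_{i+2} + v$ satisfies $xy = n_i(v)$ for a quadratic form $n_i$ on $V_i$. Since $\sum e_i = \sum \eps_i = 1$, both $e_i$ and $\eps_i$ have the same $V_i$-component $v$ as $1$. Both have trace $1$. The equations
\[
xy = n_i(v), \qquad x \Tr(s_{i+1}) + y \Tr(s_{i+2}) + \Tr(v) = 1
\]
have at most two solutions. One gives $\eps_i$, so the other determines $e_i$.
\end{proof}

\begin{lem} \label{mult}
In $H^1(k,\bZ)$ we have $\delta(\bM_{\mathrm{ad}}(k)) = \delta(R\bM_{\mathrm{ad}}(k))$.
\end{lem}

\begin{proof}
Each element of $H^1(k,\bZ)$ is the corestriction of its restriction to $L$. By \eqref{T.norm}, it is enough to show that $\bM_{\mathrm{ad}}(L) = R\bM_{\mathrm{ad}}(L)$.

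Write $L \otimes L = Le \times \Delta$, and let $C$ be the octonion algebra of $J_L$. The quadratic form $\Tr(x^\sharp)$ on $J_0(e)$ is Witt equivalent to a multiple $\gamma n_C$ of the norm of $C$. It decomposes as $n_\Delta \perp q$, and $\bM_L = \Spin(q)$. By \cite[Th.~1]{Me96}, the quotient $\PGO^+(q)(L)/R$ is the group of similarity factors of $q$, modulo squares and norms from finite extensions that make $q$ hyperbolic.

Let $a$ be a similarity factor of $q$. The $2$-fold Pfister form $\langle 1,-a\rangle n_\Delta$ is Witt equivalent to $\gamma\langle 1,-a \rangle n_C$, so both are hyperbolic. Thus $a$ is a norm from $\Delta$ and from a quadratic \'etale subalgebra $\Delta'$ of $C$. Up to a square it is then a norm from $\Delta \otimes \Delta'$ \cite[2.13]{EL76}, over which $q$ is hyperbolic.
\end{proof}

\begin{prop} \label{transfer}
Let $\bZ \to \bG$ be a homomorphism to a connected reductive $k$-group. Suppose that $\cK_J(F)$ has trivial image in $H^1(F,\bG)$ for every extension $F/k$ such that $L_F$ is not a field. Then $\cK_J(k)$ has trivial image in $H^1(k,\bG)$.
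\end{prop}

\begin{proof}
Let $m \in \cK_J(k)$. Its image in $H^1(k,\bM)$ is the class of an embedding $i_1 \colon L \to J$; let $i_0$ be the inclusion. The group $\Aut(J)(k)$ is Zariski dense in $\Aut(J)$. So after replacing $i_0$ and $i_1$ by conjugates, Lemma \ref{frames} gives an embedding $i_t$ over $k(t)$ that specializes to them at $t = 0$ and $t = 1$. By \eqref{SN}, the class of $i_t$ in $H^1(k(t),\bM)$ comes from some $m_t \in \cK_J(k(t))$.

By \eqref{inert}, $m_t$ has values $m_0, m_1 \in H^1(k,\bZ)$ at $0$ and $1$. By \eqref{T.dvr}, they have the same images in $H^1(k,\bM)$ as $1$ and $m$. That is, $m_0$ and $m_1/m$ lie in $\delta(\bM_{\mathrm{ad}}(k))$. By Lemma \ref{mult}, we may multiply $m_t$ by an element of $\delta(\bM_{\mathrm{ad}}(k(t)))$ so that $m_0 = 1$ and $m_1 = m$. This does not change its image in $H^1(k(t),\bM)$.

Let $P$ be a closed point of $\mathbb{A}^1_k$. If $L_{k(P)}$ is a field, then $m_t$ extends over the completed local ring at $P$, by \eqref{inert}. If not, its image in $H^1(k(t),\bG)$ is trivial over the completion, by hypothesis. So that image is constant by \eqref{T.line}. Comparing $t = 0$ with $t = 1$ proves the claim.
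\end{proof}

\begin{cor} \label{f5}
Isotopic Albert algebras with the same $f_5$ are isomorphic.
\end{cor}

\begin{proof}
By \eqref{A.red} we may assume that they are division algebras, say $J$ and $J^{(m)}$. Replacing $m$ by $m^3/N(m)$, we may assume $N(m) = 1$. Choose a cubic subfield $L$ containing $m$, and write $J = J(B,\tau,u,\mu)$ with $L \subset \Sym(B,\tau)$. Put $J^0 := J(B,\tau,u,1)$.

If $L_F$ is not a field, then $B_F$ is split. In that case $\mu$ is the determinant of a unitary transformation, so its class dies in $H^1$ of the special unitary group in \eqref{A.second}. Hence the pairs $(J,L)$ and $(J^0,L)$ are isomorphic over $F$. Taking $F = L$, which has odd degree, we see that the reduced algebras $J^0$ and $(J^0)^{(m)}$ have the same $f_3$ and $f_5$. Thus $m \in \cK_{J^0}(k)$. Apply Proposition \ref{transfer} to $J^0$, with $\bG = \Aut(J)$.
\end{proof}

\section{Root elements} \label{root.sec}

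Let $\bG$ be an absolutely almost simple $k$-group. A \emph{root element} is an element of the minimal nonzero nilpotent orbit in its Lie algebra. We say that $\bG$ \emph{has a root element} if this orbit has a $k$-point. The $k$-points are then dense in the orbit, because $\bG(k)$ is dense in $\bG$. The orbit has dimension $22$ in type $\ee_6$ and $58$ in type $\ee_8$.

Three general root elements generate a copy of $\mathfrak{sl}_3$ \cite{CSUW01}. We need a version in which the three are permuted by an element of order $3$.

Let $\bN \subset \bG$ be a $k$-subgroup of order $3$, and let $\bC$ be the identity component of its centralizer. Over $\kb$, choose a maximal torus containing $\bN$, and let $\Phi_0$ be the set of roots of $\bC$. Let $\Psi$ be a subsystem of type $\ay_2$ that is disjoint from $\Phi_0$, and let $\fs \cong \mathfrak{sl}_3$ be the corresponding subalgebra. We will meet three cases:
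\[
\begin{array}{cccc}
\toprule
\text{case} & \bG & \Phi_0 & \Phi_0 \cap \Psi^\perp \\
\midrule
\text{(a)} & \ee_6 & \dee_4 & \ay_2 \\
\text{(b)} & \ee_6 & 3\ay_2 & \emptyset \\
\text{(c)} & \ee_8 & \ee_6 + \ay_2 & \dee_4 \\
\bottomrule
\end{array}
\]

\begin{lem} \label{generic}
In each of these cases, if $\bG$ has a root element, then some $\bC(\kb)$-conjugate of $\fs$ is defined over $k$ and contains a $k$-rational root element.
\end{lem}

\begin{proof}
Write $\fs(x)$ for the subalgebra generated by the orbit $\bN(\kb)x$. A generator of $\bN$ acts on $\fs$ as conjugation by a diagonal matrix with entries the three cube roots of unity. So for $x \in \fs$, the subalgebra $\fs(x)$ contains the diagonal part of $x$. If $x$ is a general nilpotent matrix of rank one, its entries are nonzero and the six roots take distinct values on its diagonal part. Then $\fs(x) = \fs$. These $x$ form a variety $X$ of dimension $4$.

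Since $\fs(cx) = c\fs$ for $c \in \bC(\kb)$ and $x \in X$, the dimension of $\bC \cdot X$ is $4$ plus the dimension of the $\bC$-orbit of $\fs$. The normalizer of $\fs$ in $\bC$ contains the maximal torus and has roots $\Phi_0 \cap \Psi^\perp$. So $\bC \cdot X$ has dimension $4 + 24 - 6$, $4 + 18$, or $4 + 78 - 24$, respectively. It therefore contains a dense open subset of the minimal orbit, and with it a $k$-point $x$. The subalgebra $\fs(x)$ is as required.
\end{proof}

\section{Groups of type \texorpdfstring{$\ee_6$}{E6}} \label{E6.sec}

Let $J$ be an Albert $k$-algebra and $K$ a quadratic \'etale $k$-algebra. We write $\bG(J,K)$ for the adjoint group of $\Isom(J)$, twisted by $K$ through the automorphism $\dagger$ \cite[\S15]{GPR23}. It contains $\Aut(J)$.

\subsection*{Twisting by an algebra of degree $3$}
Let $L \subset J$ be a cubic field. The map $\ell \mapsto U_\ell$ embeds $R_{L/k}(\Gm)/\Gm$ in the adjoint group of $\Isom(J)$, and $\dagger$ acts on the image by inversion. After twisting by $K$ we obtain a torus $\bS = \bS_L$ in $\bG(J,K)$. Its $2$-torsion is $\bZ$, and its centralizer is $\Aut(J/L) \cdot \bS$.

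The same torus occurs in a second way. Let $\tau_L$ be the involution on $\End_K(L \otimes K)$ adjoint to the hermitian trace form. Then $\bS$ is the maximal torus of $\PGU(\End_K(L \otimes K),\tau_L)$ that fixes $L$. Restriction to $K$ identifies the $3$-torsion of $H^1(k,\bS)$ with the group of classes in $\Br(L \otimes K/K)$ that are inverted by conjugation.

Let $B$ be an algebra of degree $3$ over $K$ that admits a unitary involution. We say that $L$ \emph{splits} $B$ if $L \otimes K$ does. In that case $B$ determines a $3$-torsion class $\beta = \beta_L \in H^1(k,\bS)$. This class dies over every extension $F$ such that $L_F$ is not a field.

\begin{defn}
The group $\bG(J,L,B)$ is the twist of $\bG(J,K)$ by $\beta$. For $D$ central simple over $k$, we write $\bG(J,L,D)$ for $\bG(J,L,D \times D^{\mathrm{op}})$.
\end{defn}

Choose an element of $L^\times$ of trace zero and multiply it by its norm. The result defines a class in $H^1(k,\bZ)$; let $\beta_0$ be its image in $H^1(k,\bS)$.

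\begin{lem} \label{dist}
Suppose that $L$ splits $B$, and let $\tau$ be a distinguished involution on $B$. Then $(B,\tau)$ is the twist of $(\End_K(L \otimes K),\tau_L)$ by $\beta + \beta_0$. In particular, $L$ embeds in $\Sym(B,\tau)$.
\end{lem}

\begin{proof}
The twisted algebra is $B$. Twisting by $\beta_0$ alone gives an isotropic hermitian form, and $\beta$ dies over the extension $L$ of odd degree. So the twisted involution is distinguished, and \eqref{A.nine} applies.
\end{proof}

\subsection*{Subgroups of type $3\ay_2$}
Let $\cA = \Sym(A,\sigma)$ be a subalgebra of $J$, where $A$ has center $K'$. Over $\kb$, identify $J$ with the first Tits construction $\Mat_3 \oplus \Mat_3 \oplus \Mat_3$, so that $\cA$ is the first summand. The group $\SL_3^3$ acts by norm isometries:
\[
(g_1,g_2,g_3) \cdot (x_0,x_1,x_2) = (g_1 x_0 g_2^{-1},\ g_2 x_1 g_3^{-1},\ g_3 x_2 g_1^{-1}).
\]
Its image $\bH(\cA)$ in $\bG(J,K)$ is a $k$-subgroup. The kernel consists of the triples of cube roots of unity with product $1$. The third factor is the pointwise stabilizer of $\cA$ in $\Aut(J)$, and its center is the center of $\bH(\cA)$. The roots outside $\bH(\cA)$ are the weights of the tensor product of the three standard representations and of its dual. Direct computation gives
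\begin{equation} \label{formulas}
(g_1,g_2,g_3)^\dagger = (g_2,g_1,g_3), \qquad U_\ell = (\ell,\ell^{-1},1) \quad \text{for $\ell \in \cA$ of norm $1$.}
\end{equation}

Transposition on $\cA$ also exchanges the first two factors. So the Galois group permutes them through the product of the quadratic characters of $K$ and $K'$. If $K \cong K'$, each of them is $\SU(A,\sigma)$. If $L \subset \cA$, then $\bS_L \subset \bH(\cA)$, and twisting by $\beta$ changes the Brauer classes of the three factors, over a field that splits $K$ and $K'$, to
\begin{equation} \label{classes}
[A] + [B], \qquad [A] - [B], \qquad [A].
\end{equation}

\begin{prop} \label{criterion}
Let $L \subset J$ be a cubic field that splits $B$.
\begin{enumerate}
\item \label{crit.1} If $\bG(J,L,B)$ has a root element, then $J$ contains $\Sym(B,\tau)$ for some $\tau$.
\item \label{crit.2} If $J$ contains $\Sym(B,\tau)$ with $\tau$ distinguished, then $\bG(J,L,B)$ has a root element.
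\end{enumerate}
\end{prop}

\begin{proof}
\eqref{crit.1}: Let $\bN \subset \bS$ be generated by the element of $L_{\kb}$ whose coordinates are the three cube roots of unity. It is defined over $k$. Over $\kb$, choose a subalgebra $\cA \cong \Mat_3^+$ containing $L$, and let $\fs$ be the Lie algebra of the first factor of $\bH(\cA)$. By \eqref{formulas}, we are in case (a) of Lemma \ref{generic}, with $\bC = \Aut(J/L) \cdot \bS$. Since $\bS$ normalizes $\fs$, we may move $\cA$ by $\Aut(J/L)(\kb)$ so that $\fs$ is a $k$-subalgebra of $\Lie \bG(J,L,B)$ containing a rational root element.

The twisting cocycle has values in $\bS$, so $\fs$ is also defined over $k$ in $\Lie \bG(J,K)$. Hence $\fs + \fs^\dagger$ is defined over $k$ in $\Lie \Isom(J)$. Applying it to $L$ gives the subspace $\cA$, which is therefore defined over $k$, say $\cA = \Sym(A,\sigma)$. The Galois group does not exchange the first two factors, so $A$ has center $K$. Over $K$, the twisted first factor is isotropic, so $[A] = \pm[B]$ by \eqref{classes}. As $B$ and $B^{\mathrm{op}}$ give the same Jordan algebras, the claim follows.

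\eqref{crit.2}: Let $i \colon L \to \cA := \Sym(B,\tau) \subset J$ be the embedding from Lemma \ref{dist}, and put $\bG := \bG(J,i(L),B)$. By \eqref{formulas}, the first two factors of the twist of $\bH(\cA)$ in $\bG$ are the twists of $\SU(\tau_L)$ by $2\beta + \beta_0$ and by $\beta_0$. The latter is isotropic, so $\bG$ has a root element.

By \eqref{SN}, the group $\bG(J,L,B)$ is the twist of $\bG$ by a class in $\cK_J(k)$, through $\bZ \subset \bS \subset \bG$. If $L_F$ is not a field, then $\beta$ dies over $F$, and the inclusion $\bZ_F \to \bG_F \cong \bG(J,K)_F$ factors through $\Aut(J)_F$. Proposition \ref{transfer} now gives $\bG(J,L,B) \cong \bG$.
\end{proof}

\begin{prop} \label{E6.descent}
Let $J$ be a first Tits construction, $D$ a central simple $k$-algebra of degree $3$, and $L \subset J$ a cubic field that splits $D$. If $\bG := \bG(J,L,D)$ has a root element over a quadratic tower, then it has one over $k$.
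\end{prop}

\begin{proof}
By induction we may assume that the tower is a quadratic extension $E$. By density in the Weil restriction, there is a root element over $E$ that is not orthogonal to its conjugate for the Killing form. The two generate the Lie algebra of a $k$-subgroup of type $\ay_1$, whose centralizer has type $\ay_5$. This centralizer is of inner type, because $\bG$ is, and the center of the simply connected $\ay_5$ contains that of the simply connected $\ee_6$. So it is isogenous to $\SL_1(D_3 \otimes D_2)$ with $D_n$ of degree $n$.

The image of $\SL_1(D_3)$ is one member of the dual pair $\ay_2 \times \gee_2$. Over $\kb$, it acts on $J_{\kb} = \Her_3(C_0)$ by $x \mapsto gxg^\top$, and its connected centralizer is $\Aut(C_0)$. Over $k$, this centralizer is $\Aut(C)$ for an octonion algebra $C$.

Choose an extension $F$ of odd degree that splits $D_3$ and contains $L$. Then $\bG_F$ is split. The centralizer in $\bG_F$ of a split maximal torus of $\SL_1(D_3)_F$ is therefore split. Its derived group is $\Spin_8$, and contains $\Aut(C)_F$. It follows that a multiple of the $7$-dimensional pure norm form of $C_F$ is a subform of the hyperbolic form of dimension $8$. So $C_F$ is split, and hence so is $C$. A long root element of $\Aut(C)$ is a root element of $\bG$.
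\end{proof}

\section{Descent along quadratic extensions}

\begin{prop} \label{first.descent}
First Tits constructions that become isomorphic over a quadratic tower are isomorphic.
\end{prop}

\begin{proof}
Call them $J$ and $J(D,\mu)$. They have the same $g_3$, and we may assume that it is nonzero. Let $L \subset D$ be a cubic subfield. It embeds in $J$ by Lemma \ref{springer} and \eqref{A.first}. By Proposition \ref{criterion}\eqref{crit.2}, the group $\bG(J,L,D)$ has a root element over the tower. It has one over $k$ by Proposition \ref{E6.descent}. So $J$ contains $D^+$, and Lemma \ref{common} applies.
\end{proof}

To pass to general Albert algebras, we use that $f_3$ affects only the third factor of $\bH(\cA)$, whereas $B$ affects only the first two.

\begin{prop} \label{second.descent}
Albert algebras with the same $f_3$ that become isomorphic over a quadratic tower are isotopic.
\end{prop}

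\begin{proof}
Call them $J$ and $J'$. They have the same $g_3$. By the classification of reduced algebras and Proposition \ref{first.descent}, we may assume that $g_3$ and $f_3$ are nonzero. The hypotheses are unchanged if we replace $J$ or $J'$ by an isotope, since $f_3$ dies over a quadratic extension.

Choose a cubic subfield $L$ of $J'$. By Lemmas \ref{springer} and \ref{dist} and \eqref{A.sub}, after passing to isotopes we may write
\[
J = J(A,\sigma,u,\lambda), \qquad J' = J(B,\tau,v,\mu),
\]
where $\sigma$ and $\tau$ are distinguished and $L$ is embedded in both $\cA := \Sym(A,\sigma)$ and $\Sym(B,\tau)$. The centers $K'$ of $A$ and $K$ of $B$ are fields; let $E$ be a compositum.

The reduced algebras $J^0 := J(A,\sigma,u,1)$ and $J(B,\tau,v,1)$ have the same $f_3$, and both have $f_5 = 0$. They are thus isomorphic, so
\begin{equation} \label{in.reduced}
J^0 \text{ contains } \Sym(B,\tau).
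\end{equation}
Put $\bH := \bH(\cA) \subset \bG(J^0,K)$. By \eqref{A.second}, $\lambda$ defines a class with values in the center of $\bH$. Let $\xi \in H^1(k,\bH)$ be its product with $\beta_L$. Twisting $\bG(J^0,K)$ by $\xi$ gives $\bG(J,L,B)$. We will prove:
\begin{equation} \label{claim}
\text{there is a cubic field $L' \subset \cA$ that splits $B$, with $\xi = \beta_{L'}$ in $H^1(k,\bH)$.}
\end{equation}
Granting this, $\bG(J,L,B) \cong \bG(J^0,L',B)$. This group has a root element by \eqref{in.reduced} and Proposition \ref{criterion}\eqref{crit.2}. By Proposition \ref{criterion}\eqref{crit.1}, $J$ contains $\Sym(B,\tau')$ for some $\tau'$. So $J$ and $J'$ are second Tits constructions from the same algebra $B$, with the same $f_3$ and $g_3$. Such algebras are isotopic by Thakur's theorem \cite{Th99}.

\medskip
\emph{Construction of $L'$.}
The algebras $J_1 := J(A,\sigma,1,\lambda)$ and $J(B,\tau,1,\mu)$ have $f_3 = 0$, and over $E$ they are isomorphic to $J$ and $J'$. They are isomorphic to each other by Proposition \ref{first.descent}. Hence $\bG_1 := \bG(J_1,L,B)$ has a root element.

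Let $\bH_1 \subset \bG_1$ be the twist of the subgroup attached to $\cA \subset J_1$. Apply case (b) of Lemma \ref{generic} to the center of $\bH_1$, with
\[
\Psi = \{ \pm(\omega_{1i} + \omega_{2i} + \omega_{3i}) \mid i = 1,2,3 \},
\]
where $\omega_{j1}, \omega_{j2}, \omega_{j3}$ are the weights of the standard representation of the $j$-th factor. We obtain a $k$-subalgebra $\fs$ of $\Lie \bG_1$ that contains a rational root element. Its connected normalizer in $\bH_1$ is a maximal $k$-torus. The Galois action on the three pairs of opposite roots of $\fs$ defines a cubic \'etale $k$-algebra $L'$.

Over $E$, the group $\bH_1$ is of inner type, so the Galois group acts on the weights through $S_3 \times S_3 \times S_3$. It preserves $\Psi$, so it acts through the diagonal. Therefore $L'_E$ is a maximal \'etale subalgebra of each of the three algebras in \eqref{classes}. Since $[E:k]$ is prime to $3$, the algebra $L'$ splits $A$ and $B$. It is a field because $A$ is not split, and we embed it in $\cA$ by Lemma \ref{dist}.

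\medskip
\emph{The equality over $E$.}
In this step we work over $E$, and write $A$ for $A \otimes_{K'} E$. The element $u$ no longer matters: $J^0 = J(A,1)$, the group $\bH$ is a quotient of $\SL_1(A)^3$, and the pair $\bH_1 \subset \bG_1$ is the twist of $\bH \subset \bG(J^0,K)$ by $\xi$.

Let $\bT_1 \subset \SL_1(A)$ be the norm one torus of $L'$, let $\bT$ be the image of $\bT_1^3$ in $\bH$, and let $\fs^0$ be the subalgebra given by $\bT$ and $\Psi$. Over $\kb$, the subalgebras $\fs$ and $\fs^0$ are conjugate under $\bH$. So $\xi$ is represented by a cocycle in the normalizer of $\fs^0$ in $\bH$, which is an extension of $\Aut(L')$ by $\bT$. Both $\fs$ and $\fs^0$ give rise to the cubic algebra $L'$, so the image of this cocycle in $H^1(E,\Aut(L'))$ is trivial. Thus $\xi$ comes from $H^1(E,\bT)$.

We have $\bS_{L'} = \bT_1/\mu_3$, and the map
\[
\bS_{L'} \times \bS_{L'} \times \bT_1 \to \bT, \qquad (\ell,\ell',t) \mapsto (\ell,\ \ell^{-1}\ell'^{-1},\ \ell' t)
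\]
is an isomorphism. Write $(\beta_1,\beta_2,\nu)$ for a preimage of $\xi$, and recall that $H^1(E,\bS_{L'})$ is a subgroup of $\Br(E)$. Twisting by this class changes the Brauer classes of the three factors by $\beta_1$, $-\beta_1-\beta_2$ and $\beta_2$. Comparison with \eqref{classes} gives $\beta_1 = \beta_{L'}$ and $\beta_2 = 0$.

Let $J^\nu$ be the twist of $J(A,1)$ by $\nu$, through the third factor $\SL_1(A)$. The first copy of $\bS_{L'}$ centralizes $\fs$, and the derived group of its centralizer in $\bG_1$ is $\Aut(J^\nu/L')$. So $\Aut(J^\nu)$ has a nonzero nilpotent in its Lie algebra. It is then isotropic, and $J^\nu$ is not a division algebra. By \eqref{A.first}, $\nu$ dies in $H^1(E,\SL_1(A)) = E^\times/\Nrd(A^\times)$. As the third factor commutes with the first copy of $\bS_{L'}$, we conclude that $\xi = \beta_{L'}$ in $H^1(E,\bH)$.

\medskip
\emph{The equality over $k$.}
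Each of $\lambda$, $\beta_L$ and $\beta_{L'}$ dies over an extension of degree $1$ or $3$, and this remains true after any extension of $k$. So $\xi$ and $\beta_{L'}$ both become trivial over an extension of odd degree. Lemma \ref{coprime} gives \eqref{claim}.
\end{proof}

\begin{thm} \label{descent}
Let $k$ be a field of any characteristic, and let $J$ and $J'$ be Albert $k$-algebras with the same $f_3$ and $f_5$. If they become isomorphic over a quadratic tower, then they are isomorphic.
\end{thm}

\begin{proof}
In characteristic $0$, combine Proposition \ref{second.descent} with Corollary \ref{f5}.

Otherwise, choose a complete discrete valuation ring $R$ of characteristic $0$ with residue field $k$. Albert $R$-algebras are classified by torsors under the split group of type $\eff_4$ \cite[\S9]{GPR23}, so $J$ and $J'$ lift uniquely to $R$ by \eqref{T.dvr}. Lifting minimal polynomials lifts any tower of simple finite extensions of $k$ to a tower of complete discrete valuation rings of the same degrees. If $J$ and $J'$ are isomorphic over the former, their lifts are isomorphic over the latter.

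Now $J$ and $J'$ are isomorphic over a quadratic tower, and also over any extension of odd degree that makes them reduced. So the generic fibers of the lifts are isomorphic over a quadratic tower and have the same $f_3$ and $f_5$. They are isomorphic by the first case, and \eqref{T.dvr} gives $J \cong J'$.
\end{proof}

\begin{cor} \label{reduction}
Let $k$ be a field of any characteristic.
\begin{enumerate}
\item If $g_3$ classifies the first Tits constructions over $k$, then the invariants classify over $k$.
\item If the invariants classify over a quadratic extension of $k$, then they classify over $k$.
\end{enumerate}
\end{cor}

\begin{proof}
The second claim is immediate. For the first, it suffices to consider division algebras. Given $J = J(B,\tau,u,\mu)$, choose a distinguished involution $\tau_1$ on $B$. Then $J(B,\tau_1,1,\mu)$ is a first Tits construction that becomes isomorphic to $J$ over the center of $B$, so it has the same $g_3$. It follows that Albert algebras with the same $g_3$ become isomorphic over a quadratic tower, and the theorem applies.
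\end{proof}

\section{Groups of type \texorpdfstring{$\ee_8$}{E8}}

A group $\bG$ of type $\ee_8$ over a field $F$ has a Rost invariant $r(\bG) \in H^3(F,\QQ/\ZZ(2))$. Let $D$ be a central simple $F$-algebra of degree $3$. We use three facts.

\begin{enumerate}
\renewcommand{\theenumi}{R\arabic{enumi}}
\item \label{R.twist} If $\SL_1(D) \subset \bG$ is a subsystem subgroup, then twisting $\bG$ by the class of $\nu \in F^\times$ in $H^1(F,\SL_1(D))$ changes $r(\bG)$ by $\pm[D] \cup (\nu)$. See \cite{GMS03} and \cite[Lemme 7]{Gi00}.

\item \label{R.kernel} The classes in $H^3(F,\QQ/\ZZ(2))$ that die over the function field of the Severi--Brauer variety of $D$ are those in $[D] \cup F^\times$ \cite{Pey95}.

\item \label{R.split} If $r(\bG) = 0$ and $\bG$ has a root element, then $\bG$ is split. Indeed, $\bG$ then has a parabolic subgroup of semisimple type $\ee_7$. So it comes from a torsor under the split simply connected group of type $\ee_7$, whose Rost invariant has trivial kernel \cite{Ga01}.
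\end{enumerate}

Let $J$ be a first Tits construction over $F$ with $g_3(J) \in [D] \cup F^\times$, and let $L \subset J$ be a cubic field that splits $D$. Twisting the split group of type $\ee_8$ by $J$ gives a group that contains
\[
\big(\Isom(J) \times \SL(L)\big)/\{(\zeta^{-1},\zeta) \mid \zeta^3 = 1\},
\]
where $L$ is viewed as a vector space. The map $\ell \mapsto (U_\ell,\ell)$, for $\ell$ of norm $1$, embeds $\bS = R_{L/F}(\Gm)/\Gm$ in this subgroup. Twist by the class of $D$ in $H^1(F,\bS) = \Br(L/F)$. We obtain a group $\bG'$ of type $\ee_8$ with a subgroup $\bC$, the almost direct product of $\SL_1(D)$ and the simply connected cover of $\bG(J,L,D)$.

Any field that splits $D$ splits $J$ and $\bG'$. By \eqref{R.kernel} and \eqref{R.twist}, there is a $\nu \in F^\times$ such that twisting $\bG'$ by $(\nu) \in H^1(F,\mu_3)$, through the center of $\bC$, gives a group $\bG$ with $r(\bG) = 0$. It still contains $\bC$.

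\begin{prop} \label{E8}
Over any extension of $F$, the group $\bG$ is split if and only if $J$ contains $D^+$.
\end{prop}

\begin{proof}
If $L$ does not remain a field, then $D$, $J$ and $\bG$ all split and both conditions hold. So we may assume that the extension is $F$ itself. If $J$ contains $D^+$, then $\bG$ is split by Proposition \ref{criterion}\eqref{crit.2} and \eqref{R.split}.

Suppose that $\bG$ is split. The roots outside $\bC$ are the weights of $J \otimes L$ and their negatives. Let $\Psi$ consist of the weights of the three vectors $\eps_i \otimes \eps_i$ and their negatives, where $(\eps_i)$ is the frame of $L$. We are in case (c) of Lemma \ref{generic}, with $\bN$ the center of $\bC$. Let $\fs$ be the subalgebra that the lemma provides. By Propositions \ref{E6.descent} and \ref{criterion}\eqref{crit.1}, it suffices to find a root element of $\bG(J,L,D)$ over a quadratic extension. As $\fs$ is isotropic, we may therefore assume that it is split.

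The connected centralizer of $\fs$ is then the derived group of a Levi subgroup of $\bG$. So it is $\Isom(J_s)$, for $J_s$ the split Albert algebra. The roots in $\Phi_0 \cap \Psi^\perp$ give an $F$-subgroup $\bM$ of type $\dee_4$ that lies in both $\Isom(J_s)$ and the $\ee_6$-factor of $\bC$. The subspace of $J_s$ fixed by $\bM$ is a cubic \'etale subalgebra $L''$ of an isotope of $J_s$, and $\bM$ is its pointwise stabilizer. This isotope is again split. By \eqref{SN}, the isomorphism class of $\Aut(J_s/L'')$ does not depend on the embedding of $L''$. Choosing $L'' \subset \Mat_3(F)^+ \subset J_s$, we see that $\bM$ contains a split subsystem subgroup $\SL_3$. This gives the required root element.
\end{proof}

\section{Classification over rational function fields} \label{rational.sec}

We first record what happens over a complete field; compare \cite[\S\S7--8]{PT26}.

\begin{lem} \label{local}
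Let $J$ and $J'$ be first Tits constructions over $\kappa((\pi))$ with the same $g_3$. Then they are isomorphic, or both are division algebras defined over $\kappa$.
\end{lem}

\begin{proof}
We may assume $g_3 \neq 0$. A central division algebra of degree $3$ over $\kappa((\pi))$ is either defined over $\kappa$, or cyclic of the form $(\chi,\pi')$ with $\chi$ unramified and $\pi'$ a uniformizer. In $J((\chi,\pi'),c)$ we may take $c$ to be a unit. So by Lemma \ref{common}\eqref{common.2}, we can write $J = J(D,\lambda)$ and $J' = J(D',\lambda')$ with $D$ and $D'$ defined over $\kappa$.

Up to sign, the residue of $g_3$ is $v(\lambda)[D] = v(\lambda')[D']$. If it is nonzero, then $D^+ \cong D'^+$ and Lemma \ref{common}\eqref{common.1} applies. If it is zero, then $3$ divides $v(\lambda)$ and $v(\lambda')$, so both algebras are defined over $\kappa$.
\end{proof}

\begin{prop} \label{rigid}
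Let $J$ and $J'$ be first Tits constructions over $k(t)$ with the same $g_3$. If they are isomorphic over $k((t))$, then they are isomorphic.
\end{prop}

\begin{proof}
We may assume that they are division algebras. Write $J' = J(D,\mu)$, choose a cubic subfield $L$ of $D$, and embed it in $J$ by Lemma \ref{springer}. Let $\bG'$, $\nu$ and $\bG$ be as in the previous section. We claim that, over the completion $F = \kappa((\pi))$ at any closed point of $\mathbb{A}^1_k$, the group $\bG$ is defined over $\kappa$.

If $J_F \cong J'_F$, then $\bG_F$ is split by Proposition \ref{E8}. Otherwise $J_F$ comes from a division algebra $J_0$ over $\kappa$, so no totally ramified extension splits it. Every cubic subfield of $D_F$ splits $J_F$. Hence $D_F$ is defined over $\kappa$, and $L_F$ comes from a cubic field $L_0$ over $\kappa$. This field embeds in $J_0$ by Lemma \ref{springer}. By \eqref{SN} and \eqref{inert}, the pair $(J_F,L_F)$ is defined over $\kappa$, and therefore so is $\bG'_F$. Thus $[D] \cup (\nu) = \pm r(\bG')$ has zero residue, and $3$ divides $v(\nu)$. This proves the claim.

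By \eqref{T.line}, $\bG$ is defined over $k$. It is split over $k((t))$ by Proposition \ref{E8}, so it is split by \eqref{T.dvr}. Proposition \ref{E8} now shows that $J$ contains $D^+$, and $J \cong J'$ by Lemma \ref{common}.
\end{proof}

\begin{thm} \label{ascent}
Let $k$ be a field of characteristic $0$. If the invariants classify over $k$, then they classify over $k((t))$ and over $k(t)$.
\end{thm}

\begin{proof}
By Corollary \ref{reduction} it suffices to treat first Tits constructions. Lemma \ref{local} does this over $k((t))$, and then Proposition \ref{rigid} does it over $k(t)$.
\end{proof}

The hypothesis holds when $H^3(k,\ZZ/3) = 0$, since then all Albert $k$-algebras are reduced. This gives the following.

\begin{cor} \label{examples}
The invariants classify over every purely transcendental extension of $\CC$, of $\RR$, of a number field, of a $p$-adic field, or of the function field of a complex curve or surface. \qed
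\end{cor}

By Corollary \ref{reduction}, they also classify over subfields of index $2$ in these fields. An example is the function field of a smooth complex cubic threefold, which is not rational.

Proposition \ref{rigid} also has a consequence over arbitrary fields.

\begin{cor} \label{exchange}
Let $k$ be a field of any characteristic, and let $D$ and $D'$ be central simple $k$-algebras of degree $3$. If $b \in k^\times$ is a reduced norm from $D \otimes D'^{\mathrm{op}}$, then $J(D,b) \cong J(D',b)$.
\end{cor}

\begin{proof}
Write $b = \Nrd(x)$. In characteristic $0$, put $b_t := \Nrd(1 + t(x-1))$. The algebras $J(D,b_t)$ and $J(D',b_t)$ have the same $g_3$, and both are split over $k((t))$. So they are isomorphic over $k(t)$, and we specialize at $t = 1$ by \eqref{T.dvr}. In positive characteristic, lift $D$, $D'$ and $x$ to a complete discrete valuation ring of characteristic $0$ and use \eqref{T.dvr} again.
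\end{proof}

\section{Classification in characteristic \texorpdfstring{$3$}{3}}

Let $k$ have characteristic $3$, and write $\Omega^n$ for its module of absolute differential $n$-forms. The map $\wp \colon \Omega^n \to \Omega^n/d\Omega^{n-1}$ is defined by
\[
\wp(a \dlog c_1 \wedge \dots \wedge \dlog c_n) = (a^3 - a) \dlog c_1 \wedge \dots \wedge \dlog c_n.
\]
For $n = 1$ its cokernel is the $3$-torsion of $\Br(k)$, and $a \dlog c$ corresponds to the cyclic algebra $[a,c)$. Every central simple algebra of degree $3$ has this form. For $n = 2$ the cokernel is the group in which $g_3$ takes its values, and $[a,c) \cup (b)$ is the class of $a \dlog c \wedge \dlog b$ \cite{PR97}.

Suppose that $k$ is finitely generated, with $3$-basis $t_1,\dots,t_r$. Order the pairs $s = (i,j)$ with $i < j$ lexicographically. Put $\omega_s := \dlog t_i \wedge \dlog t_j$, and let $\Omega^2_{<s}$ be the span of the $\omega_{s'}$ with $s' < s$. We use Kato's lemma, see \cite[\S1]{Ka82} or \cite[\S9.6]{GS06}: \emph{if $(x^3 - x)\omega_s \in \Omega^2_{<s} + d\Omega^1$, then after an extension of degree prime to $3$, the form $x\omega_s$ is congruent modulo $\Omega^2_{<s}$ to a sum of forms $\dlog y \wedge \dlog z$.}

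Fix $b \in k^\times$. Call two algebras $D$ and $D'$ of degree $3$ \emph{adjacent} if $[D] - [D']$ has index dividing $3$ and $([D] - [D']) \cup (b) = 0$. In that case $b$ is a reduced norm from $D \otimes D'^{\mathrm{op}}$, by \eqref{A.red} and \eqref{A.first}.

\begin{lem} \label{chain}
If $[D] \cup (b) = [D'] \cup (b) \neq 0$, then $D$ and $D'$ are joined by a chain of adjacent algebras.
\end{lem}

\begin{proof}
We may assume that $k$ is finitely generated. Write $D = [a,c)$ and $D' = [-a',c')$. The form
\[
\omega := \dlog b \wedge (a \dlog c + a' \dlog c')
\]
is congruent to some $\wp(\eta)$ modulo exact forms, and $db \wedge dc \neq 0$.

If $\dlog c' = x \dlog b + y \dlog c$ for some $x, y \in k$, then $[-a'y,c)$ is adjacent to both $D$ and $D'$. Otherwise, choose a $3$-basis that begins with $t_1 = b$, $t_2 = c$, $t_3 = c'$. Then $\omega$ involves only the two smallest pairs, $(1,2)$ and $(1,3)$.

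If the largest pair occurring in $\eta$ exceeds $(1,3)$, Kato's lemma lets us remove that term, after an extension of degree prime to $3$, without changing $\wp(\eta)$. Repeating this, and then taking the trace down to $k$ and dividing by the degree, we may assume that $\eta$ involves only $(1,2)$ and $(1,3)$. So after changing $a$ and $a'$ by elements of the form $x^3 - x$, which does not change $D$ or $D'$, the form $\omega$ is exact.

Decompose $k = \bigoplus_\theta k^3 t^\theta$, where $\theta$ runs over $\{0,1,2\}^r$, and write $a = \sum a_\theta$ and $a' = \sum a'_\theta$ accordingly. For $f \in k^3 t^\theta$ we have $df = f \sum \theta_i \dlog t_i$. Since $\omega$ is exact, $a_0 = a'_0 = 0$ and each component of $\omega$ is closed.

Let $a_*$ and $a'_*$ be the sums of the components with $\theta = (\theta_1,0,\dots,0)$. The forms $a_* \dlog b \wedge \dlog c$ and $a'_* \dlog b \wedge \dlog c'$ are exact. So $D_1 := [a - a_*,c)$ is adjacent to $D$, and $D'_1 := [-a' + a'_*,c')$ is adjacent to $D'$.

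For every other $\theta$, closedness says that there is an $f_\theta \in k^3 t^\theta$ with
\[
a_\theta \dlog c + a'_\theta \dlog c' = f_\theta \sum_{i \ge 2} \theta_i \dlog t_i = df_\theta - \theta_1 f_\theta \dlog b.
\]
Summing over these $\theta$, we find that $[D_1] - [D'_1]$ is the class of $[e,b)$ for some $e \in k$. So $D_1$ and $D'_1$ are adjacent.
\end{proof}

\begin{thm} \label{char3}
Over a field of characteristic $3$, Albert algebras with the same $f_3$, $f_5$ and $g_3$ are isomorphic.
\end{thm}

\begin{proof}
Call them $J$ and $J'$; we may assume that they are division algebras. By Theorem \ref{descent}, we are free to replace $k$ by a quadratic tower. So we may assume that both are first Tits constructions, say $J = J(D,b)$.

The purely inseparable field $k(\sqrt[3]{b})$ kills $g_3$. By Lemma \ref{springer} and \eqref{A.first}, there is an $x \in J' \setminus k$ with $x^3 = b$. By \eqref{A.sub}, after a further extension of degree at most $2$, the element $x$ lies in a subalgebra $A^+$ of $J'$, with $A$ central simple of degree $3$. Since $A$ is split by $k(\sqrt[3]{b})$, it is a cyclic algebra $(\chi,b)$ \cite[\S9.1]{GS06}. Write $J' = J(A,c)$ and put $D' := (\chi,c)^{\mathrm{op}}$. Then $g_3(J') = [D'] \cup (b)$, and the two parts of Lemma \ref{common} give $J' \cong J(D',b)$.

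By Lemma \ref{chain}, $D$ and $D'$ are joined by a chain of adjacent algebras. Applying Corollary \ref{exchange} at each step gives $J(D,b) \cong J(D',b)$.
\end{proof}

\begin{cor} \label{final}
Let $k$ be a field of characteristic $3$ or one of the fields in Corollary \ref{examples}.
\begin{enumerate}
\item Albert $k$-algebras are isotopic if and only if they have the same $f_3$ and $g_3$.
\item A torsor under a $k$-group of type $\eff_4$ that has a zero-cycle of degree $1$ is trivial.
\end{enumerate}
\end{cor}

\begin{proof}
Every Albert algebra has an isotope with $f_5 = 0$. For division algebras this follows from \eqref{A.nine} and \eqref{A.second}, and for reduced ones take $\Her_3(C,\langle 1,-1,1\rangle)$. This gives the first claim. For the second, the torsor is the variety of isomorphisms between two Albert algebras. By restriction and corestriction they have the same invariants, so they are isomorphic.
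\end{proof}

\end{document}
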